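# First $L^p$-cohomology of amenable groups and of groups with an amenable normal subgroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cornulier and Tessera determined which connected Lie groups, and which algebraic groups over local fields of characteristic zero, have non-zero first reduced $L^p$-cohomology. We extend their theorem to every second countable locally compact group having a closed cocompact subgroup with non-compact amenable radical. This covers amenable groups, groups with non-compact identity component, and linear algebraic groups over local fields of any characteristic. In particular, the first reduced $\ell^p$-cohomology of every countable amenable group vanishes for all $1<p<\infty$, which is the degree-one case of a conjecture of Gromov. We prove the same vanishing for every finitely generated group that has an asymptotic cone without cut-points.

## 1. Introduction

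All groups are locally compact and second countable. We write $|\cdot|$ for left Haar measure and $\Delta$ for the modular function, so that $|Ag|=\Delta(g)|A|$. Put $\rho(g)f(x)=f(xg)$.

For $1\le p<\infty$, let $D^p(G)$ be the space of measurable $f:G\to\mathbf R$ such that $b_f(g)=\rho(g)f-f$ defines a continuous map $G\to L^p(G)$. Put
$$\ell_f(g)=\|b_f(g)\|_p .$$
We topologize $D^p(G)$ by the seminorms $\sup_{g\in Q}\ell_f(g)$, with $Q$ compact. Let $B^p(G)$ be the closure of $L^p(G)+\mathbf R$. The first reduced $L^p$-cohomology of $G$ is
$$\overline{H^1_p}(G)=D^p(G)/B^p(G).$$

### Previous results

Let $G$ be a connected Lie group, or a linear algebraic group over a non-Archimedean local field of characteristic zero. Building on Pansu [Pa] and Tessera [Te], Cornulier and Tessera [CT, Theorem 1 and Corollary 3] proved the following trichotomy.

- If $G$ is amenable and unimodular, then $\overline{H^1_p}(G)=0$ for all $p>1$.
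- If $G$ is non-elementary Gromov-hyperbolic, then $\overline{H^1_p}(G)\ne0$ for large $p$.
- Otherwise, $\overline{H^1_p}(G)=0$ for all $p\ge1$.

Their proof uses the structure theory of Lie and algebraic groups. Caprace, Cornulier, Monod and Tessera [CCMT] later described all amenable hyperbolic locally compact groups.

For finitely generated groups, the first item is the degree-one case of Gromov's conjecture that amenable groups have no reduced $\ell^p$-cohomology [Gr, §8]. The main known cases are:

- $p=2$, also for groups with an infinite amenable normal subgroup (Cheeger and Gromov [CG]);
- all $p>1$, for groups with controlled Følner sequences (Tessera [Te]; Thom [Th] allows more general coefficients);
- $1<p\le2$ for all amenable groups, and all $p>1$ for Liouville groups (Gournay [Go1]);
- all $p>1$, for many solvable groups (Gournay [Go2]).

The degree-one case is still referred to as a conjecture in [OTY, §5], from September 2026.

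### New results

**Theorem A.** *Suppose that $G$ has a closed cocompact subgroup $L$ which has a non-compact closed amenable normal subgroup.*

1. *If $G$ is amenable and unimodular, then $\overline{H^1_p}(G)=0$ for all $1<p<\infty$.*
2. *If $G$ is non-elementary Gromov-hyperbolic, there is $p_0<\infty$ such that $\overline{H^1_p}(G)\neq0$ if and only if $p>p_0$.*
3. *Otherwise, $\overline{H^1_p}(G)=0$ for all $1\le p<\infty$.*

*The hypothesis holds in each of the following cases:*

- (a) *$G$ is amenable and non-compact;*
- (b) *the identity component $G_0$ is non-compact;*
- (c) *$G=\mathbf G(K)$ is non-compact, where $\mathbf G$ is a linear algebraic group over a local field $K$ of any characteristic.*

Compact generation is not assumed. The new content lies in the vanishing statements. The value of $p_0$ then comes from [CT] and is recalled in Section 6.

Say that $\xi\in G$ *contracts* a closed normal subgroup $H$ if there is a compact $U\subset H$ such that every compact $M\subset H$ satisfies $\xi^jM\xi^{-j}\subset U$ for all large $j$. Call $G$ *focal* if $H=\ker\Delta$ is non-compact and is contracted by some $\xi$ with $\Delta(\xi)>1$ for which $H\rtimes\langle\xi\rangle$ is cocompact in $G$. The core of Theorem A is the following.

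**Theorem B.** *Let $G$ have a non-compact closed amenable normal subgroup. If $\overline{H^1_p}(G)\ne0$ for some $1<p<\infty$, then $G$ is focal. In particular, $G$ is not unimodular.*

Discrete groups are unimodular, so we obtain:

**Corollary C.** *Let $\Gamma$ be a countable group which is amenable or has an infinite amenable normal subgroup. Then $\overline{H^1_p}(\Gamma)=0$ for all $1<p<\infty$.*

This proves Gromov's conjecture in degree one. Equivalently [Pu], every $p$-harmonic function of finite $p$-energy on the Cayley graph of a finitely generated amenable group is constant. The group $\mathbf Z$ shows that $p=1$ must be excluded. We make no claim about higher degrees.

Our last result is a geometric counterpart of Theorem A(3), with no hypothesis on subgroups.

**Theorem D.** *If a finitely generated group $\Gamma$ has an asymptotic cone without cut-points, then $\overline{H^1_p}(\Gamma)=0$ for all $1<p<\infty$. The same conclusion holds for every finitely generated group satisfying a non-trivial law.*

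For $p=2$ this says that the first $\ell^2$-Betti number vanishes. That was known for free Burnside groups of large prime exponent [FK] and of large odd exponent [FB].

### Method and credits

The key step is Lemma 3.1. Under an isoperimetric hypothesis, a nearly smallest set satisfying a concavely perturbed Følner condition has no cheap cuts. Translates of such sets exhaust the group. This yields a Sobolev inequality modulo constants for all functions of finite energy. We apply it with a kernel built from $\ell_f$ itself.

The extremal choice is akin to the extraction of expanding subgraphs in [KS]. We also use the following known ideas:

- the passage from growth to isoperimetry [CS], and the classical level-set proof of Sobolev inequalities;
- the criterion of having one value at infinity, and harmonic representatives [Go1, Go2];
- Tessera's averaging method [Te];
- the invariant representatives of [Pa, CT];
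- the combination of mixing with conjugation of cocycles, as in [PT].

## 2. Preliminaries

We have $\|\rho(g)v\|_p=\Delta(g)^{-1/p}\|v\|_p$ and
$$b_f(gh)=b_f(g)+\rho(g)b_f(h).\tag{2.1}$$
Hence the continuous function $\ell_f$ is symmetric and subadditive on $\ker\Delta$. We always use real-valued Borel representatives of functions.

Say that a function $u$ *has value $c$ at infinity* if $|\{|u-c|>t\}|<\infty$ for every $t>0$. On a non-compact group there is at most one such $c$.

**Lemma 2.1.** *Let $1\le p<\infty$. Bounded functions are dense in $D^p(G)$. If $f\in D^p(G)$ has a value at infinity, then $f\in B^p(G)$.*

*Proof.* Let $\theta_j(t)=\operatorname{sgn}(t)\min\{(|t|-1/j)_+,\,j\}$ and $f_j=\theta_j\circ f$. Since $\theta_j$ is 1-Lipschitz, we have pointwise
$$|b_{f_j}(g)-b_{f_j}(g')|\le|b_f(g)-b_f(g')|.$$
So the maps $b_{f_j}:G\to L^p(G)$ are equicontinuous. By dominated convergence, $b_{f_j}(g)\to b_f(g)$ in $L^p$ for each $g$. Thus $f_j\to f$ in $D^p(G)$.

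If $f$ has a value at infinity, subtract it. Then each $f_j$ is bounded and vanishes outside a set of finite measure, so $f_j\in L^p(G)$. ∎

In Sections 3–5 we fix $1<p<\infty$.

## 3. A Sobolev inequality on amenable groups

Let $N$ be non-compact, amenable and unimodular. Let $k:N\to(0,\infty)$ be Borel, with $k(s^{-1})=k(s)$ and $\int k=1$. For Borel sets $A,B$ and Borel functions $u$, put
$$e(A,B)=\int_A\int_Bk(x^{-1}y)\,dy\,dx,\qquad P(A)=e(A,N\setminus A),$$
$$\mathcal E(u)=\int_N\int_N|u(x)-u(y)|^p\,k(x^{-1}y)\,dy\,dx .$$
These quantities are invariant under left translation, and $e$ is symmetric. For disjoint sets of finite measure,
$$2e(A,B)=P(A)+P(B)-P(A\cup B).\tag{3.1}$$

Set $\alpha=1-\frac1{2p}$ and $\phi(t)=\min(t,t^\alpha)$. Throughout this section we assume that, for some $\kappa>0$,
$$P(A)\ge2\kappa\,\phi(|A|)\qquad\text{whenever }|A|<\infty.\tag{3.2}$$

**Lemma 3.1.** *For every $0<\varepsilon\le\kappa/2$ there is a Borel set $F$ with $0<|F|<\infty$ such that:*

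- (i) $\int_{N\setminus F}k\le2\varepsilon$;
- (ii) *$e(A,F\setminus A)\ge\frac{\kappa}{4p}\phi(|A|)$ for every Borel $A\subset F$ with $\varepsilon\le|A|\le|F|/2$.*

*Proof.* Let $\mathcal F$ be the family of Borel sets $F$ with $0<|F|<\infty$ and
$$P(F)\le\varepsilon|F|+\kappa\,\phi(|F|).\tag{3.3}$$

This family is non-empty. Indeed, choose a compact $Q$ with $\int_{N\setminus Q}k\le\varepsilon/2$. Since $N$ is amenable and unimodular, the inverse of a left Følner set gives a compact $F$ of positive measure with $|F\setminus Fs^{-1}|\le\varepsilon|F|/2$ for all $s\in Q$. Then
$$P(F)=\int_N k(s)\,|F\setminus Fs^{-1}|\,ds\le\varepsilon|F|.$$

Now choose $F\in\mathcal F$ with
$$|F|<\varepsilon+\inf_{F'\in\mathcal F}|F'|.$$
By (3.2) and (3.3), $\kappa\phi(|F|)\le\varepsilon|F|$. This gives $P(F)\le2\varepsilon|F|$. It also gives $\phi(|F|)\le|F|/2$, which forces $|F|\ge2$.

Let $A$ be as in (ii), and put $B=F\setminus A$, $a=|A|$, $b=|B|$. Both $a$ and $b$ lie in $[\varepsilon,|F|-\varepsilon]$, so neither $A$ nor $B$ belongs to $\mathcal F$. In (3.1) the terms linear in the measure cancel, and we get
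$$2e(A,B)\ge\kappa\big(\phi(a)+\phi(b)-\phi(a+b)\big).$$
Since $b\ge\max(1,a)$,
$$\phi(a+b)-\phi(b)=(a+b)^\alpha-b^\alpha\le\alpha ab^{\alpha-1}\le\alpha\phi(a).$$
Thus $2e(A,B)\ge\kappa(1-\alpha)\phi(a)$, which is (ii).

Finally,
$$\int_F\Big(\int_{N\setminus x^{-1}F}k\Big)dx=P(F)\le2\varepsilon|F|.$$
So $x^{-1}F$ satisfies (i) for some $x\in F$. It still satisfies (ii), by left invariance. ∎

**Proposition 3.2.** *There is $C=C(p,\kappa)$ such that every Borel function $u$ with $\mathcal E(u)<\infty$ has a value $c$ at infinity, and*
$$|\{|u-c|>t\}|\le C\left(\frac{\mathcal E(u)}{t^p}+\frac{\mathcal E(u)^2}{t^{2p}}\right)\qquad\text{for all }t>0.$$

*Proof.* Write $E=\mathcal E(u)$. Take $\varepsilon$ and $F$ as in Lemma 3.1, and let $m$ be a median of $u$ on $F$. For $t\ge0$, the set $A_t=F\cap\{u>m+t\}$ has measure at most $|F|/2$. For $v\ge\varepsilon$, put
$$\tau(v)=\inf\{t\ge0:|A_t|\le v\}.$$
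This is finite, and $|A_{\tau(v)}|\le v$ by right continuity.

For $\tau(2v)\le t<\tau(v)$ we have $|A_t|>v$, so (ii) applies to $A_t$. By Tonelli's theorem and Hölder's inequality,
$$\begin{aligned}
\frac{\kappa}{4p}\,\phi(v)\big(\tau(v)-\tau(2v)\big)
&\le\int_{\tau(2v)}^{\tau(v)}e(A_t,F\setminus A_t)\,dt\\
&\le\int_{A_{\tau(2v)}}\int_N|u(x)-u(y)|\,k(x^{-1}y)\,dy\,dx\\
&\le(2v)^{1-1/p}E^{1/p}.
\end{aligned}$$
Note that $v^{1-1/p}/\phi(v)=\max(v^{-1/p},v^{-1/(2p)})$, and that $\tau$ vanishes for large arguments. Summing over $v,2v,4v,\dots$ gives
$$\tau(v)\le r(v):=C_1E^{1/p}\big(v^{-1/p}+v^{-1/(2p)}\big),$$
where $C_1\ge1$ depends only on $p$ and $\kappa$. The same argument applies to $-u$, so
$$|F\cap\{|u-m|>r(v)\}|\le2v\qquad\text{for all }v\ge\varepsilon.\tag{3.4}$$

Apply this with $\varepsilon_j=2^{-j}\kappa$ for $j\ge1$, obtaining sets $F_j$ and medians $m_j$. By (i), the Borel–Cantelli lemma and the positivity of $k$, almost every point of $N$ lies in all but finitely many $F_j$.

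Choose $R$ with $|\{|u|\le R\}|>2$. By Fatou's lemma, $|F_j\cap\{|u|\le R\}|>2$ for large $j$. Then (3.4) with $v=1$ gives $|m_j|\le R+r(1)$. Pass to a subsequence along which $m_j\to c$. Fatou's lemma and (3.4) now give
$$|\{|u-c|>r(v)\}|\le2v\qquad\text{for all }v>0.$$

Given $t>0$, put $\sigma=E/t^p$. Then
$$r(v)=C_1t\big((\sigma/v)^{1/p}+(\sigma^2/v)^{1/(2p)}\big),$$
which is at most $t$ whenever $v>(2C_1)^{2p}(\sigma+\sigma^2)$. The result follows. ∎

## 4. Growth along a normal subgroup

In this section $N$ is a non-compact closed amenable normal subgroup of $G$, contained in $\ker\Delta$. The modular function of a closed normal subgroup is the restriction of $\Delta$, so $N$ is unimodular. We normalize Haar measures so that Weil's formula holds:
$$\int_Gh=\int_{G/N}\int_Nh(xn)\,dn\,d\dot x .$$
For compact $U\subset G$ and any $x\in G$, left invariance gives
$$|\{n\in N:xn\in U\}|_N\le|N\cap U^{-1}U|_N<\infty.\tag{4.1}$$

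Fix $f\in D^p(G)$ and write $b=b_f$, $\ell=\ell_f$. For $R>0$, put
$$V(R)=|\{n\in N:\ell(n)\le R\}|_N\in(0,\infty].$$
Let $d=2p(p+1)$.

**Proposition 4.1 (fast growth).** *If $V(2^j)\ge2^{dj}$ for all large $j$, then $f\in B^p(G)$. In particular, this holds if $V$ takes the value $\infty$.*

*Proof.* **Step 1: the kernel.** For all $j\ge j_0$, choose a symmetric Borel set $T_j\subset N\cap\{\ell\le2^j\}$ with $2^{dj}\le|T_j|_N<\infty$. By $\sigma$-compactness there is a symmetric Borel function $k_0>0$ on $N$ with $\int k_0(1+\ell^p)<\infty$. Let $k$ be the probability density proportional to
$$k_0+\sum_{j\ge j_0}2^{-(p+1)j}\,\frac{1_{T_j}}{|T_j|_N}.$$
Then $I:=\int_Nk\,\ell^p<\infty$.

Let $A\subset N$ have finite measure, and let $j\ge j_0$ be least with $2^{dj}\ge2|A|_N$. For every $x\in A$, at least half of $xT_j$ lies outside $A$. Also $2^{dj}\le C_0\max(1,|A|_N)$, with $C_0$ independent of $A$. Since $(p+1)/d=1/(2p)$, there are constants $c_1,c_2>0$ independent of $A$ such that
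$$P(A)\ge c_12^{-(p+1)j}|A|_N\ge c_2\,|A|_N\max(1,|A|_N)^{-1/(2p)}=c_2\,\phi(|A|_N).$$
So (3.2) holds.

**Step 2: the values at infinity agree across cosets.** Define
$$\beta(x,g)=\int_N|f(xng)-f(xn)|^p\,dn,\qquad E(x)=\int_Nk(s)\beta(x,s)\,ds,$$
$$m(x,a,t)=|\{n\in N:|f(xn)-a|>t\}|_N .$$
These are Borel functions which depend on $x$ only through $xN$. The number $E(x)$ is the energy $\mathcal E$ of $n\mapsto f(xn)$. By Weil's formula,
$$\int_{G/N}\beta(x,g)\,d\dot x=\ell(g)^p,\qquad\int_{G/N}E(x)\,d\dot x=I.\tag{4.2}$$
So $E(x)<\infty$ for almost every $x$. For such $x$, Proposition 3.2 shows that $n\mapsto f(xn)$ has a value $c(x)$ at infinity.

Let $\chi:G\to(0,\infty)$ be the continuous homomorphism with $|gAg^{-1}|_N=\chi(g)|A|_N$. If $|f(xn)-a|>2t$, then either $|f(xg\cdot g^{-1}ng)-a|>t$ or $|f(xng)-f(xn)|>t$. Hence
$$m(x,a,2t)\le\chi(g)\,m(xg,a,t)+t^{-p}\beta(x,g).\tag{4.3}$$

By Fubini's theorem, there is $x_0$ with $E(x_0)<\infty$ and $\beta(x_0,g)<\infty$ for almost every $g$. Taking $a=c(x_0g)$ in (4.3) shows that $c(x_0g)=c(x_0)$ for almost every $g$. Put $c=c(x_0)$. Then, for almost every $y\in G$ and all $t>0$,
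$$m(y,c,t)\le C\big(t^{-p}E(y)+t^{-2p}E(y)^2\big).\tag{4.4}$$

**Step 3: integration over the cosets.** We first remove the quadratic term. Let $U$ be a compact neighbourhood of $1$ in $G$. By Weil's formula and (4.1),
$$\int_UE(xg)\,dg\le I\,|N\cap U^{-1}U|_N\qquad\text{for every }x.$$
So there is $M$, independent of $x$, such that $U_x=\{g\in U:E(xg)\le M\}$ has measure at least $|U|/2$.

Fix $t>0$. Average (4.3), with $a=c$, over $g\in U_x$. Using (4.4) and $E(xg)^2\le ME(xg)$, we get
$$m(x,c,2t)\le C'\int_U\big(E(xg)+\beta(x,g)\big)\,dg,$$
with $C'$ independent of $x$. Integrating over $G/N$ and using (4.2),
$$|\{|f-c|>2t\}|_G\le C'\int_U\big(\Delta_{G/N}(g)^{-1}I+\ell(g)^p\big)\,dg<\infty .$$
So $f$ has value $c$ at infinity on $G$, and Lemma 2.1 applies. ∎

**Proposition 4.2 (slow growth).** *Suppose that $G$ is unimodular and $f$ is bounded. If there is $K\ge1$ such that $V(2R)\le KV(R)<\infty$ along a sequence $R\to\infty$, then $f\in B^p(G)$.*

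*Proof.* Let $R$ range over that sequence. On $N$, put $w=(\frac32R-\ell)_+$ and $\mu_R=w/\int w$. Then
$$\int w\ge\tfrac12RV(R),\qquad\|\mu_R\|_\infty\le3/V(R).$$
The last quantity tends to $0$ because $N$ is non-compact.

Write $\rho(\mu)v(x)=\int_Nv(xn)\mu(n)\,dn$. If $v\in C_c(G)$, then $\rho(\mu_R)v$ is bounded in $L^1(G)$, and it tends to $0$ uniformly by (4.1). Since $p>1$, it tends to $0$ in $L^p(G)$. The operators $\rho(\mu_R)$ are contractions of $L^p(G)$, so
$$\|\rho(\mu_R)v\|_p\to0\qquad\text{for every }v\in L^p(G).\tag{4.5}$$

Put $f_R=\rho(\mu_R)f$. Then $f_R-f=\int b(n)\mu_R(n)\,dn$ lies in $L^p(G)$ and has norm at most $\frac32R$.

Suppose that $\ell(g)\le R/4$. Put $w^g(n)=w(g^{-1}ng)$ and $\mu_R^g=w^g/\int w^g$. Thus $\mu_R^g$ is the density of the image of $\mu_R$ under $n\mapsto gng^{-1}$. As $G$ is unimodular,
$$|\ell(g^{-1}ng)-\ell(n)|\le2\ell(g).$$
So $w$ and $w^g$ vanish outside $\{\ell\le2R\}$, and
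$$\|\mu_R^g-\mu_R\|_1\le\frac{2\|w^g-w\|_1}{\int w}\le\frac{4\ell(g)V(2R)}{RV(R)/2}\le\frac{8K\ell(g)}R.\tag{4.6}$$
Since $f_R(xg)=\int f(xng)\mu_R^g(n)\,dn$ and $\int(\mu_R^g-\mu_R)=0$, we have
$$b_{f_R}(g)=\rho(\mu_R^g)\,b(g)+\int_Nb(n)\,(\mu_R^g-\mu_R)(n)\,dn.\tag{4.7}$$
The two terms have $L^p$-norm at most $\ell(g)$ and $16K\ell(g)$ respectively.

If instead $\ell(g)>R/4$, then $\ell_{f_R}(g)\le\ell(g)+3R\le13\ell(g)$. In both cases,
$$\ell_{f_R}(g)\le17K\,\ell(g).\tag{4.8}$$

Now fix $g$ and let $R\to\infty$. The first term of (4.7) tends to $0$ in norm, by (4.5) and (4.6). The second is bounded in $L^p$, and it tends to $0$ uniformly because $f$ is bounded. Hence $b_{f_R}(g)\to0$ weakly in $L^p(G)$.

Let $Q\subset G$ be compact and let $\varepsilon>0$. Choose $g_1,\dots,g_r$ such that each $g\in Q$ satisfies $\ell(g_i^{-1}g)<\varepsilon$ for some $i$. By Mazur's lemma in $L^p(G)^r$, some finite convex combination $h$ of the $f_R$ satisfies $\ell_h(g_i)<\varepsilon$ for all $i$. By (4.8) and subadditivity,
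$$\sup_Q\ell_h\le(1+17K)\varepsilon.$$
Since $f-h\in L^p(G)$, we conclude that $f\in B^p(G)$. ∎

## 5. Proof of Theorem B

Let $A$ be a non-compact closed amenable normal subgroup of $G$. Put $H=\ker\Delta$ and $N=A\cap H$.

The group $N$ is non-compact. Otherwise $A$ would be compact-by-abelian, hence unimodular. Then $\Delta|_A=\Delta_A=1$, so $A=N$ would be compact. Thus Section 4 applies to $N$.

### The unimodular case

Suppose that $G$ is unimodular, and let $f\in D^p(G)$ be bounded. If Proposition 4.1 does not apply, then $V(2^j)<2^{dj}$ for infinitely many $j$. In particular $V$ is finite. Moreover,
$$V(2^{j+1})\le2^{d+1}V(2^j)\qquad\text{for infinitely many }j,$$
since otherwise $V(2^j)\ge c\,2^{(d+1)j}$ for some $c>0$ and all large $j$. So Proposition 4.2 applies.

In either case $f\in B^p(G)$. By Lemma 2.1, $\overline{H^1_p}(G)=0$.

### The non-unimodular case

Let $f\in D^p(G)\setminus B^p(G)$, and choose $\xi$ with $\Delta(\xi)>1$. As in [CT, Lemma 2.1], add to $f$ the $L^p$-convergent series $\sum_{j\ge0}\rho(\xi^j)b_f(\xi)$. We may then assume that $\rho(\xi)f=f$. Writing $b=b_f$ and $\ell=\ell_f$, we obtain
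$$\ell(\xi g\xi^{-1})=\Delta(\xi)^{-1/p}\ell(g)\qquad\text{for all }g\in G.\tag{5.1}$$

By Proposition 4.1, $V(R)<\infty$ for every $R$. It follows that the closed set $N_R=N\cap\{\ell\le R\}$ is compact. Otherwise $N_{R+1}$ would contain infinitely many disjoint left translates of a compact identity neighbourhood of $N$ contained in $N_1$. So $\ell$ is proper on $N$, and therefore unbounded on $N$.

**Claim.** *For every $r\ge1$, the closed set*
$$\Omega_r=\{g\in G:\ r^{-1}\le\Delta(g)^{1/p}\le r,\ \ \ell(g)\le r\}$$
*is compact.*

Suppose that a sequence $g_i\in\Omega_r$ leaves every compact set. The operators $\rho(g_i)$ are uniformly bounded on $L^p(G)$. Testing on compactly supported functions shows that they tend to $0$ in the weak operator topology.

Fix $n\in N$ and put $n_i=g_i^{-1}ng_i$. Applying (2.1) to $ng_i=g_in_i$ gives
$$\|b(n)-\rho(g_i)b(n_i)\|_p=\|b(g_i)-\rho(n)b(g_i)\|_p\le2r.\tag{5.2}$$
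Thus $\ell(n_i)\le r(\ell(n)+2r)$. So the $n_i$ stay in a compact subset of $N$, and the $b(n_i)$ stay in a norm-compact subset of $L^p(G)$. Hence $\rho(g_i)b(n_i)\to0$ weakly. By (5.2) and weak lower semicontinuity of the norm, $\ell(n)\le2r$. Since $n$ was arbitrary, this contradicts the unboundedness of $\ell$ on $N$. The claim is proved.

The group $H\supset N$ is non-compact. By (5.1), every compact $M\subset H$ satisfies $\xi^jM\xi^{-j}\subset\Omega_1\subset H$ for large $j$. So $\xi$ contracts $H$.

Finally, consider the closed subgroup
$$G_1=\Delta^{-1}\big(\Delta(\xi)^{\mathbf Z}\big)=H\rtimes\langle\xi\rangle,$$
and put $r=\Delta(\xi)^{1/p}$. Given $g\in G$, choose $i\in\mathbf Z$ with $1\le\Delta(g\xi^i)\le\Delta(\xi)$. By (5.1), the element $g'=\xi^j(g\xi^i)\xi^{-j}$ lies in $\Omega_r$ for large $j$. Also $g'^{-1}g\in G_1$. Thus $G=\Omega_rG_1$, and $G$ is focal. ∎

## 6. Proof of Theorem A

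We use four known facts.

**(F1)** The space $\overline{H^1_p}$ is invariant under coarse equivalence, and in particular under passage to a closed cocompact subgroup [CT, Appendix B].

**(F2)** If $G$ is non-amenable or non-unimodular, then $B^p(G)=L^p(G)+\mathbf R$ [CT, §1].

**(F3)** If $G$ is non-elementary hyperbolic, then $\overline{H^1_p}(G)\ne0$ for large $p$ ([Te] together with [CT, Proposition 4.1]).

**(F4)** If $\xi$ contracts a non-compact group $H$, then $H\rtimes_\xi\mathbf Z$ is non-elementary hyperbolic [CCMT, Theorem A]. For $p\ge1$, its $\overline{H^1_p}$ is non-zero exactly when $p>p_0$ [CT, Theorem 7 and the following paragraph]. Here $p_0=0$ if $H_0$ is compact. Otherwise
$$p_0=\log\delta/\log\lambda,$$
where $\xi^{-1}$ multiplies the Haar measure of $H$ by $\delta$, and $\lambda$ is the least modulus greater than $1$ of an eigenvalue of $\xi^{-1}$ on the Lie algebra of $H_0/W$. The group $W$ is the maximal compact normal subgroup of $H_0$.

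*Proof of (1).* The group $G$ is non-compact, so Theorem B applies with $G$ itself as the normal subgroup.

*Proof of (2).* By (F3), (F1) and Theorem B, the group $L$ is focal. Apply (F4) and (F1) to its cocompact subgroup $H\rtimes\langle\xi\rangle$.

*Proof of (3).* If $L$ were focal, then $G$ would be non-elementary hyperbolic by (F4). So Theorem B and (F1) give $\overline{H^1_p}(G)=0$ for all $p>1$.

For $p=1$, let $f\in D^1(G)$ be bounded. Then $f\in D^2(G)$, and $D^2(G)=L^2(G)+\mathbf R$ by the case $p=2$ and (F2). So $f$ has a value at infinity. The two assertions of Lemma 2.1 give $\overline{H^1_1}(G)=0$.

It remains to check the hypothesis in cases (a)–(c).

*Case (a).* Take $L=G$.

*Case (b).* Let $A$ be the amenable radical of $G$. If $A$ is non-compact, take $L=G$. Suppose that $A$ is compact. By [BM, Theorem 3.3.3], $G/A$ has an open subgroup of finite index of the form $S\times D$. Here $S$ is a connected adjoint semisimple Lie group without compact factors, and $D$ is totally disconnected. Since $G_0$ is non-compact, $S\ne1$. Let $B$ be a minimal parabolic subgroup of $S$, and let $L$ be the preimage of $B\times D$. Then $L$ is cocompact, and the preimage of $B$ is a non-compact closed amenable normal subgroup of $L$.

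*Case (c).* The Archimedean case follows from (b), because $G$ then has finitely many components. Otherwise, embed $\mathbf G$ in $\mathrm{GL}_n$, and let $G$ act on the compact space of full flags in $K^n$. The orbits of an algebraic action on $K$-points are locally closed [BZ, §§6.8 and 6.15]. In a minimal non-empty closed invariant set, every orbit is therefore open and dense, so such a set is a single compact orbit. The stabilizer $L$ of a flag in this orbit is closed, cocompact and solvable. It is non-compact because $G$ is. ∎

## 7. Proof of Theorem D

A finitely generated group satisfying a non-trivial law is either virtually cyclic or has no cut-points in any asymptotic cone [DS, §6]. By Corollary C, it is therefore enough to treat a non-amenable group $\Gamma$ having an asymptotic cone without cut-points.

Fix a finite symmetric generating set $S$ containing $1$, and write $|x|_S$ for word length. The following lemma is a standard relation between cut-points and divergence.

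**Lemma 7.1.** *For every $0<\sigma<1$ there are an integer $M\ge1$ and infinitely many $n$ with the following property. Any $a,b\in\Gamma$ with $\sigma n\le|a|_S,|b|_S\le n$ are joined by a path of length at most $Mn$, all of whose vertices $y$ satisfy $|y|_S\ge n/M$.*

*Proof.* Otherwise there are $M(n)\to\infty$ and, for all large $n$, pairs $a_n,b_n$ for which the property fails with $M=M(n)$.

Let $\mathcal C$ be a cone without cut-points, with ultrafilter $\omega$, integer scaling constants $d_i$, and base point $o$ represented by $1$. The sequences $(a_{d_i})$ and $(b_{d_i})$ define points $a,b\ne o$. Since $\mathcal C\setminus\{o\}$ is connected, it contains a finite chain $a=z_0,\dots,z_r=b$ with
$$d(z_j,z_{j+1})<\tfrac12\min\{d(o,z_j),d(o,z_{j+1})\}.$$
Indeed, being joined by such a chain is an equivalence relation with open classes.

Represent the $z_j$ by sequences in $\Gamma$, and join consecutive representatives by geodesics. For some constant $C$ and $\omega$-almost every $i$, this gives a path from $a_{d_i}$ to $b_{d_i}$ of length at most $Cd_i$, at distance at least $d_i/C$ from $1$. This is a contradiction once $M(d_i)\ge C$. ∎

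Define
$$\mathsf Rv(x)=\frac1{\#S}\sum_{s\in S}v(xs),\qquad\mathsf Lv(x)=\frac1{\#S}\sum_{s\in S}v(sx).$$
By Kesten's criterion and interpolation, both operators have norm less than $1$ on $\ell^r(\Gamma)$ for every $1<r<\infty$.

Let $(s_j)_{j\in\mathbf Z}$ be independent and uniform in $S$. Define the two-sided random walk by $X_0=1$ and $X_j=X_{j-1}s_j$ for $j\in\mathbf Z$.

**Lemma 7.2.** *Let $q\ge2$ be an integer and let $0\le h\in\ell^q(\Gamma)$. Put $Z(y)=\sum_{j=0}^{m-1}h(X_j^{-1}y)$. Then*
$$\mathbb E\|Z\|_q\le C\,m^{1/q}\|h\|_q,$$
*where $C$ is independent of $h$ and $m$.*

*Proof.* Let $\theta<1$ be the largest of the norms of $\mathsf L$ on $\ell^{q/i}(\Gamma)$, for $1\le i\le q-1$.

Fix $j_1\le\dots\le j_q$ and substitute $y=X_{j_1}z$. The process $(X_j^{-1}X_{j_1}z)_{j\ge j_1}$ is a Markov chain started at $z$, with transition operator $\mathsf L$. Hence, by repeated use of Hölder's inequality,
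$$\mathbb E\sum_y\prod_{i=1}^qh(X_{j_i}^{-1}y)
=\big\|h\,\mathsf L^{j_2-j_1}\big(h\cdots\mathsf L^{j_q-j_{q-1}}h\big)\big\|_1
\le\theta^{\,j_q-j_1}\|h\|_q^q .$$
Summing over the indices gives $\mathbb E\|Z\|_q^q\le q!\,(1-\theta)^{1-q}\,m\,\|h\|_q^q$. Apply Jensen's inequality. ∎

Let $f\in D^p(\Gamma)$ be bounded. The function
$$u=\lim_{j\to\infty}\mathsf R^jf=f+\sum_{j\ge0}\mathsf R^j(\mathsf Rf-f)$$
is bounded and satisfies $\mathsf Ru=u$ and $u-f\in\ell^p(\Gamma)$. By Lemma 2.1, it suffices to prove that $u$ is constant.

Suppose that it is not. After a left translation, $u$ is non-constant on $S$, so
$$\eta:=\mathbb E\,|u(s_1)-u(s_0^{-1})|>0.$$

We have $\mathbb P(X_{\pm n}=x)\le\|\mathsf R\|_{2\to2}^n$ for every $x$, and balls grow at most exponentially. So for small enough $\sigma>0$, the event
$$\mathcal A_n=\{|X_n|_S\ge\sigma n\ \text{ and }\ |X_{-n}|_S\ge\sigma n\}$$
has probability tending to $1$. Take $M$ and $n$ from Lemma 7.1, and put
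$$m=\Big\lfloor\frac n{2M}\Big\rfloor,\qquad W_n=\sum_{j=0}^{m-1}\big|u(X_j^{-1}X_n)-u(X_j^{-1}X_{-n})\big|.$$

*Lower bound.* We have $X_j^{-1}X_n=s_{j+1}\cdots s_n$ and $X_j^{-1}X_{-n}=s_j^{-1}\cdots s_{-n+1}^{-1}$. Since $\mathsf Ru=u$, the conditional expectation of $u(X_j^{-1}X_n)-u(X_j^{-1}X_{-n})$ given $s_j$ and $s_{j+1}$ is $u(s_{j+1})-u(s_j^{-1})$. By Jensen's inequality,
$$\mathbb EW_n\ge\eta m.\tag{7.1}$$

*Upper bound.* Fix an integer $q\ge\max(p,2)$, and put
$$h_n(x)=1_{\{|x|_S\ge n/(2M)\}}\max_{s\in S}|u(xs)-u(x)|.$$
Since $u\in D^p(\Gamma)$, we have $\|h_n\|_q\to0$. Let $Z$ be as in Lemma 7.2, with $h=h_n$.

On $\mathcal A_n$, Lemma 7.1 gives a path $y_0,\dots,y_l$ from $X_{-n}$ to $X_n$ with $l\le Mn$ and $|y_i|_S\ge n/M$. Erasing loops, we may assume that its vertices are distinct. For $0\le j<m$ we have $|X_j^{-1}y_i|_S\ge n/(2M)$. Summing the increments of $u(X_j^{-1}\,\cdot\,)$ along the path gives
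$$W_n\le\sum_{i<l}Z(y_i)\le(Mn)^{1-1/q}\|Z\|_q .$$
Outside $\mathcal A_n$ we use the bound $W_n\le2m\|u\|_\infty$. By Lemma 7.2,
$$\mathbb EW_n\le C(Mn)^{1-1/q}m^{1/q}\|h_n\|_q+2m\|u\|_\infty\,\mathbb P(\mathcal A_n^c)=o(n)$$
along the infinite set of $n$ given by Lemma 7.1. This contradicts (7.1). ∎
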